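\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\mm}{\mathsf m}
\newcommand{\jj}{\mathsf j}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\heat}{\mathrm{heat}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ker}{Ker}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\arabic*)},itemsep=4pt,leftmargin=*}

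\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[The clustering instability of granular gases]{The clustering instability of granular gases\\ and their Navier--Stokes limit for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Boltzmann equation for inelastic hard spheres in a periodic box, near its homogeneous cooling state. We prove that, for every restitution coefficient in $(0,1)$, this state is nonlinearly unstable in all large boxes: arbitrarily small perturbations produce a density contrast of fixed size. For nearly elastic collisions we determine the critical size of the box to leading order, and we construct self-similar solutions whose density stays nonconstant forever. We also justify the limiting Navier--Stokes--Fourier system for large data of low regularity, on both sides of the stability threshold.
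\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gas of grains that lose energy at each collision, and receive none from outside, cools down. If it is spatially homogeneous, its temperature decays like the inverse square of time, which is Haff's law~\cite{Haff}. In 1993, Goldhirsch and Zanetti~\cite{GZ} and McNamara~\cite{McN} found by simulations and hydrodynamic arguments that homogeneous cooling does not survive in a large container: vortices appear and the grains gather into clusters. We refer to Villani's survey~\cite{Vil} for a mathematical discussion of this phenomenon. Our purpose is to prove the instability for the nonlinear Boltzmann equation, and to describe its onset by a hydrodynamic limit when the collisions are nearly elastic.

\subsection{The kinetic equation}

The density $\mathsf F(\mathsf t,x,v)$ of grains, with $x\in\T^3=(\R/2\pi\Z)^3$ and $v\in\R^3$, solves
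\begin{equation}\label{eq:phys}
\partial_{\mathsf t}\mathsf F+\eps\, v\cdot\nabla_x\mathsf F=Q_\alpha(\mathsf F,\mathsf F).
\end{equation}
Here $\eps>0$ is the Knudsen number, so that the box has side $2\pi/\eps$ in microscopic units, and $\alpha\in(0,1]$ is the restitution coefficient. With $w=v-v_*$, the velocities after a collision are
\[
v'=v-\tfrac{1+\alpha}4(w-|w|\sigma),\qquad v_*'=v_*+\tfrac{1+\alpha}4(w-|w|\sigma),\qquad \sigma\in\mathbb S^2 .
\]
If $\mathrm d\sigma$ is the uniform probability on the sphere, the symmetric bilinear operator $Q_\alpha$ is defined by
\[
\int Q_\alpha(f,g)\psi\d v=\frac12\iiint|w|f(v)g(v_*)\big(\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)\big)\d\sigma\d v_*\d v .
\]
The first two terms define the gain part $Q^+_\alpha$, and $Q_\alpha(f,f)=Q^+_\alpha(f,f)-\nu[f]f$ with $\nu[f]=|\cdot|*f$. Mass and momentum are conserved. Energy is not: $|v'|^2+|v_*'|^2\le|v|^2+|v_*|^2$, and
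\begin{equation}\label{eq:energy}
\int Q_\alpha(f,g)|v|^2\d v=-\frac{1-\alpha^2}8\,\mathcal E(f,g),\qquad \mathcal E(f,g):=\iint|w|^3f(v)g(v_*)\d v_*\d v .
\end{equation}

For $\alpha<1$ we call \emph{cooling profile} a positive radial function $G$ with finite moments of all orders, such that $\int G=1$, $\int|v|^2G=3$ and
\[
\kappa\dv_v(vG)=Q_\alpha(G,G),\qquad\text{where necessarily}\quad\kappa=\frac{1-\alpha^2}{48}\,\mathcal E(G,G)>0 .
\]
We use two results of Mischler and Mouhot, whose normalization differs from ours by a dilation. A cooling profile exists for every $\alpha\in(0,1)$, see~\cite{MM1}. For $\alpha$ close to $1$ it is unique, and by~\cite{MM2}
\begin{equation}\label{eq:MM}
G\longrightarrow\mu:=(2\pi)^{-\frac32}e^{-\frac{|v|^2}2}\quad\text{in }L^1(\la v\ra^q\mathrm dv)\text{ for all }q,\quad\text{as }\alpha\to1 .
\end{equation}
In particular $\kappa\sim\frac4{3\sqrt\pi}(1-\alpha)$. For $\alpha=1$ we set $G=\mu$ and $\kappa=0$.

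The change of unknown $\mathsf F(\mathsf t,x,v)=(1+\kappa\mathsf t)^3F(\tau,x,(1+\kappa\mathsf t)v)$, with $\kappa\tau=\log(1+\kappa\mathsf t)$, leaves the spatial density unchanged. It turns~\eqref{eq:phys} into
\begin{equation}\label{eq:F}
\partial_\tau F+\eps\, v\cdot\nabla_xF+\kappa\dv_v(vF)=Q_\alpha(F,F).
\end{equation}
The stationary solution $G$ of~\eqref{eq:F} is the \emph{homogeneous cooling state}.

\subsection{Hydrodynamic limit}

Cooling and viscosity act on the same time scale when $\alpha=\alpha(\eps)$ satisfies
\begin{equation}\label{eq:scaling}
\alpha\to1,\qquad \kappa/\eps^2\to\lambda\in(0,\infty)\qquad\text{as }\eps\to0 .
\end{equation}
In this regime we write $F(\tau)=G+\eps f^\eps(t)$ with $t=\eps^2\tau$, so that
\begin{equation}\label{eq:f}
\partial_tf^\eps+\eps^{-1}v\cdot\nabla_xf^\eps=\eps^{-2}\big(2Q_\alpha(G,f^\eps)-\kappa\dv_v(vf^\eps)\big)+\eps^{-1}Q_\alpha(f^\eps,f^\eps).
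\end{equation}
The moments of a function, and the function associated with a vector $(\rho,u,\theta)\in\C^5$, are denoted by
\[
\mm f=(\rho[f],u[f],\theta[f]):=\int f\,\Big(1,v,\frac{|v|^2-3}3\Big)\d v,\qquad
\jj(\rho,u,\theta):=\Big(\rho+u\cdot v+\theta\,\frac{|v|^2-3}2\Big)\mu .
\]
Thus $\mm\jj=\mathrm{Id}$, and $\mathbf P_0:=\jj\mm$ is a projector onto the kernel of $L:=2Q_1(\mu,\cdot)$. The limit of $f^\eps$ should be $\jj(\rho,u,\theta)$, where
\begin{equation}\label{eq:NSF}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u-\nu_\NS\Delta u+\nabla p&=\lambda u,&\qquad \dv u&=0,\\
\partial_t\theta+u\cdot\nabla\theta-\nu_\heat\Delta\theta&=\tfrac35\lambda\theta,& \rho+\theta&=0 .
\end{aligned}\right.
\end{equation}
The transport coefficients are those of the elastic gas. With $\mathbf\Phi=v\otimes v-\frac13|v|^2\mathrm{Id}$ and $\mathbf\Psi=\frac12(|v|^2-5)v$, and with $L^{-1}$ the inverse of $L$ on $\Ker\mm$, they are
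\[
\nu_\NS:=-\int\mathbf\Phi_{12}\,L^{-1}(\mathbf\Phi_{12}\mu)\d v>0,\qquad
\nu_\heat:=-\frac25\int\mathbf\Psi_1\,L^{-1}(\mathbf\Psi_1\mu)\d v>0 .
\]
Among mean-free solutions, the rest state of~\eqref{eq:NSF} loses its stability at
\[
\lambda_c:=\min\big(\nu_\NS,\tfrac53\nu_\heat\big).
\]

\subsection{Functional framework and notation}

Cooling profiles do not have Gaussian tails, so we work in $E:=L^1(\la v\ra^3\mathrm dv)$ and $E_+:=L^1(\la v\ra^4\mathrm dv)$. The definition of $Q_\alpha$ gives, uniformly in $\alpha$,
\begin{equation}\label{eq:Q}
\|Q_\alpha(\phi,\psi)\|_E+\|Q^+_\alpha(\phi,\psi)\|_E\lesssim\mathsf b(\phi,\psi):=\|\phi\|_E\|\psi\|_{E_+}+\|\phi\|_{E_+}\|\psi\|_E .
\end{equation}
If $\widehat f(k)$, $k\in\Z^3$, are the Fourier coefficients of $f$ in $x$, we set
\[
\|f\|_\W:=\sum_k\|\widehat f(k)\|_E,\qquad\|f\|_{\W_+}:=\sum_k\|\widehat f(k)\|_{E_+},\qquad
\|f\|_\eps:=\sum_k\big(\la k\ra^{-1}+\eps\big)\|\widehat f(k)\|_E .
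\]
Estimate~\eqref{eq:Q} also holds with $\W,\W_+$ in place of $E,E_+$, and we keep the notation $\mathsf b$ for its right-hand side.

A \emph{solution} of~\eqref{eq:F} on an interval $I$ is a real function in $C(I;\W)\cap L^1_{\rm loc}(I;\W_+)$ that satisfies the equation in Duhamel form. A perturbation $h$, or the function $G+h$, is \emph{normalized} if $\rho[h]$ and $u[h]$ have zero mean on $\T^3$. This property is preserved in time, since the first mean is constant and the second is proportional to $e^{\kappa\tau}$.

Let $\mathsf n$ be one of the moments $\rho$ and $u$. For given $\eps$, we say that $G$ is \emph{$\mathsf n$-unstable} if there is $\delta_0>0$ with the following property: for every $\delta>0$, there is a nonnegative normalized solution $F$ of~\eqref{eq:F} on some interval $[0,\tau_\delta]$ such that
\[
\|F(0)-G\|_\W\le\delta\qquad\text{and}\qquad\big\|\mathsf n[F(\tau_\delta)-G]\big\|_{L^1(\T^3)}\ge\delta_0 .
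\]
The last quantity vanishes for every normalized homogeneous solution. So $F$ moves away from all homogeneous states, and not only from $G$.

\subsection{State of the art}

In physics, the instability is derived by linearizing hydrodynamic equations that are obtained formally from~\eqref{eq:phys}, see~\cite{GZ,McN,BDKS}. The corresponding modes of the linearized Boltzmann operator were studied formally by Dufty and Brey~\cite{DB}. Inhomogeneous cooling states were found in hydrodynamic models in~\cite{SMM,MFV}.

The rigorous theory is mostly concerned with stability. For the homogeneous equation with $\alpha$ close to $1$, Mischler and Mouhot~\cite{MM2} proved that the cooling profile attracts the solutions. In the inhomogeneous case, Alonso~\cite{Alo} constructed solutions near vacuum. For a gas heated by a thermal bath, Tristani~\cite{Tri} proved the stability of the homogeneous state, and Rey~\cite{Rey} studied the spectrum of the linearized operator.

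The closest work is that of Alonso, Lods and Tristani~\cite{ALT1,ALT2}. They introduced the regime~\eqref{eq:scaling}, proved the stability of $G$, and derived a system of the form~\eqref{eq:NSF} by weak convergence. They assume that $\lambda$ is small and that the fluctuation is small in a Sobolev algebra in $x$. Their proof rests on the decay of the linearized semigroup, which is false beyond the threshold. To our knowledge, neither the nonlinear instability of $G$, nor the value of the threshold, nor the existence of inhomogeneous cooling states has been proved for the Boltzmann equation.

For elastic collisions, the spectral approach to the Navier--Stokes limit goes back to Ellis and Pinsky~\cite{EP} and Bardos and Ukai~\cite{BU}. Gallagher and Tristani~\cite{GT} removed the smallness of the data by building the kinetic solution around the fluid one. Carrapatoso, Gallagher and Tristani~\cite{CGT} reached data of critical regularity. They use a norm in which the critical fluid norm has weight one while the algebra norm carries a power of $\eps$, and they absorb the large linear term by subdividing the time interval. We adapt their method. It suits our problem because the slow modes need not decay: it is enough to control them on the interval where the fluid solution is given.

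\subsection{Main results}

Our first result holds for any inelasticity.

\begin{theo}\label{th:1}
Let $\alpha\in(0,1)$ and let $G$ be any cooling profile. There is $\eps_0>0$ such that $G$ is $\rho$-unstable for every $\eps\le\eps_0$.
\end{theo}

For nearly elastic collisions we can locate the transition.

\begin{theo}\label{th:2}
Assume~\eqref{eq:scaling}. For $\eps$ small enough the following holds.
\begin{enumerate}
\item If $\lambda<\lambda_c$, there are $\eta_0,c,C>0$, independent of $\eps$, such that every normalized datum with $\|f_{\rm in}\|_\eps\le\eta_0$ generates a unique global solution of~\eqref{eq:f}, and
\[
\eps\|f^\eps(t)\|_\W\le Ce^{-ct}\|f_{\rm in}\|_\eps .
\]
\item If $\lambda>\nu_\NS$, then $G$ is $u$-unstable. If $\lambda>\frac53\nu_\heat$, then $G$ is $\rho$-unstable.
\end{enumerate}
\end{theo}

On both sides of the threshold, large fluctuations are governed by~\eqref{eq:NSF}.

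\begin{theo}\label{th:3}
Assume~\eqref{eq:scaling}. Let $T<\infty$; if $\lambda<\lambda_c$, the value $T=\infty$ is also allowed. Let $V=(\rho,u,\theta)$ be a mean-free solution of~\eqref{eq:NSF} such that
\begin{equation}\label{eq:V}
\sum_k\Big(\la k\ra^{-1}\sup_{t<T}|\widehat V(t,k)|+\la k\ra\int_0^T|\widehat V(t,k)|\d t\Big)<\infty ,
\end{equation}
and set $g:=\jj V$. Let $f^\eps_{\rm in}$ be normalized data such that
\begin{equation}\label{eq:data}
\sum_k\la k\ra^{-1}\big\|\widehat f^\eps_{\rm in}(k)-\widehat g(0,k)\big\|_E+\eps\|f^\eps_{\rm in}\|_\W\xrightarrow[\eps\to0]{}0 .
\end{equation}
For $\eps$ small enough, \eqref{eq:f} has a unique solution on $[0,T)$ with datum $f^\eps_{\rm in}$, and
\[
\|f^\eps-g\|_{L^2(0,T;\W)}+\eps\|f^\eps\|_{L^\infty(0,T;\W)}\xrightarrow[\eps\to0]{}0 .
\]
The function $G+\eps f^\eps$ is nonnegative if it is so initially. If $T=\infty$, then $f^\eps(t)$ tends to zero exponentially in $\W$ as $t\to\infty$.
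\end{theo}

Finally, a density contrast can persist forever.

\begin{theo}\label{th:4}
Let $\alpha<1$ be close enough to $1$. For every small enough $s>0$, there are $\eps>0$ with $\frac3{10}\kappa\le\nu_\heat\eps^2\le\frac9{10}\kappa$ and a nonnegative normalized stationary solution $H$ of~\eqref{eq:F} such that
\[
\|H-G\|_{\W_+}=O(s),\qquad\int H(x,v)\d v=1+2s\cos x_1+O(s^2).
\]
Hence $(1+\kappa\mathsf t)^3H(x,(1+\kappa\mathsf t)v)$ is a global solution of~\eqref{eq:phys} whose density is nonconstant and independent of time.
\end{theo}

\begin{rem}
By Theorem~\ref{th:2}, the critical side of the box is $\pi\big(3\sqrt\pi\,\lambda_c/(1-\alpha)\big)^{1/2}$ to leading order. Numerically $\nu_\NS/\nu_\heat\approx0.66$, so vortices become unstable before clusters do, as predicted in~\cite{GZ,McN}. We do not use this value.
\end{rem}

\begin{rem}
The space in~\eqref{eq:V} is the scaling-critical space used by Lei and Lin~\cite{LL} for the Navier--Stokes equations. Its size is not restricted, and $V(0)$ may be unbounded. Nonnegative data satisfying~\eqref{eq:data} always exist: keep the frequencies $|k|\le\eps^{-1/2}$ of $g(0)$ and multiply by $\mathbf 1_{|v|\le\eps^{-1/8}}G/\mu$.
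\end{rem}

\begin{rem}
Our results concern the onset of clustering. The constant $\delta_0$ depends on $G$ and $\eps$ and is not explicit, and we say nothing about the very dense clusters seen at late times in simulations. The case $\lambda=\lambda_c$ is not decided by Theorem~\ref{th:2}.
\end{rem}

\subsection{Sketch of the proof and plan of the paper}

Thermal velocities decay while momentum is conserved. In the variables of~\eqref{eq:F}, this makes $\kappa>0$ an eigenvalue of the linearized operator at wave vector zero. Normalization removes this eigenvalue at $k=0$, but it persists for long waves, where it is coupled to the density by the continuity equation. To use it without knowing the rest of the spectrum, we write the linearized operator as a dissipative operator plus one of \emph{finite rank}. We then construct a solution that leaves $G$ at $\tau=-\infty$ along the chosen mode, and show that it is automatically nonnegative.

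When $\alpha\to1$, the same splitting separates five slow modes from a strongly damped remainder. This is the structure needed for the fixed point argument of~\cite{CGT}, which we carry out in Wiener algebras, as used for kinetic equations in~\cite{DLSS}.

Section~\ref{sec:prelim} states the linear results and a positivity estimate. In Section~\ref{sec:proofs} we deduce the theorems from them and from a list of estimates on the difference between the kinetic and fluid solutions. The linear results are proved in Section~\ref{sec:linear}, those estimates in Section~\ref{sec:delta}, and positivity in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

For $\xi\in\R^3$ we set
\[
\Lambda(\xi)\phi:=2Q_\alpha(G,\phi)-\kappa\dv_v(v\phi)-iv\cdot\xi\,\phi,\qquad R(z,\xi):=(z-\Lambda(\xi))^{-1}.
\]
The domain $\{\phi\in E_+:\kappa\dv_v(v\phi)\in E\}$ does not depend on $\xi$. The linearization of~\eqref{eq:F} acts on the mode $k$ as $\Lambda(\eps k)$, and is denoted by $\Lambda$. From~\eqref{eq:energy} we get the moment identity
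\begin{equation}\label{eq:moments}
\mm\Lambda(\xi)\phi=\kappa\,\mathsf d\phi-i\mm(v\cdot\xi\,\phi),\qquad
\mathsf d\phi:=\Big(0,\ u[\phi],\ \frac23\int|v|^2\phi\d v-4\,\frac{\mathcal E(G,\phi)}{\mathcal E(G,G)}\Big).
\end{equation}

\begin{prop}\label{p:general}
Let $\alpha\in(0,1]$ and $G$ be given. Each $\Lambda(\xi)$ generates a $C_0$ semigroup on $E$, and there are $b,C_0>0$ such that the following holds.
\begin{enumerate}
\item In $\{\re z\ge-b\}$, the spectrum of $\Lambda(\xi)$ consists of finitely many eigenvalues of finite algebraic multiplicity. Away from them, $R(z,\xi):E\to E_+$ is analytic in $(z,\xi)$. It exists and has norm at most $C_0$ if $|z|+|\xi|\ge C_0$.
\item Let $-b\le\gamma_0<\gamma$, and assume that $\|R(z,\xi)\|_{E\to E}\le C_1$ on the line $\re z=\gamma_0$. If $\phi$ is annihilated by the spectral projector of $\Lambda(\xi)$ associated with $\{\re z>\gamma_0\}$, then
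\[
\sup_{\tau\ge0}e^{-\gamma\tau}\|e^{\tau\Lambda(\xi)}\phi\|_E+\int_0^\infty e^{-\gamma\tau}\|e^{\tau\Lambda(\xi)}\phi\|_{E_+}\d\tau\le C(\gamma_0,\gamma,C_1)\|\phi\|_E .
\]
\end{enumerate}
The constants do not depend on $\xi$, and they are uniform for $\alpha$ near $1$.
\end{prop}

For $\alpha$ near $1$ the slow modes can be computed. They are indexed by $\star\in\{\NS,\heat,+,-\}$. We set
\[
a_\NS=1,\qquad a_\heat=\tfrac35,\qquad a_\pm=-\tfrac3{10},\qquad\nu_\pm=\tfrac23\nu_\NS+\tfrac13\nu_\heat ,
\]
and for $\omega=\xi/|\xi|$,
\[
\cP^0_\NS(\rho,u,\theta)=(0,u-(u\cdot\omega)\omega,0),\qquad\cP^0_\heat(\rho,u,\theta)=\tfrac{3\theta-2\rho}5\,(-1,0,1).
\]

\begin{prop}\label{p:slow}
Let $\bar\lambda,e>0$. There are $\xi_0\in(0,1]$ and $\sigma_0,C>0$ such that the following holds for $\alpha<1$ close enough to $1$. For $|\xi|\le\xi_0$, the operator $\Lambda(\xi)$ has a spectral projector $\Pi(\xi)$ of rank five, of the form $\Pi=J\mm\Pi$, where $J(\xi):\C^5\to E_+$ and $\mm J=\mathrm{Id}$. Both $J$ and $\Pi:E\to E_+$ are bounded by $C$. We set $\Pi(\xi)=0$ for $|\xi|>\xi_0$.
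\begin{enumerate}
\item For all $\xi$, the function $\phi^\sharp(\tau):=e^{\tau\Lambda(\xi)}(1-\Pi(\xi))\phi$ satisfies
\[
\sup_{\tau\ge0}e^{\sigma_0\tau}\|\phi^\sharp\|_E+\int_0^\infty e^{\sigma_0\tau}\|\phi^\sharp\|_{E_+}\d\tau\le C\|\phi\|_E,\qquad
\sup_{\tau\ge0}e^{\sigma_0\tau}\|\phi^\sharp\|_{E_+}\le C\|\phi\|_{E_+}.
\]
\item If $\kappa/\bar\lambda\le|\xi|^2\le\xi_0^2$, then $\Lambda(\xi)J=J\sum_\star z_\star\cP_\star$. The $\cP_\star(\xi)$ are complementary projectors of $\C^5$ bounded by $C$, with $\cP_\NS=\cP^0_\NS$. The eigenvalues $z_\heat,z_+,z_-$ are distinct, their projectors have rank one, and
\begin{equation}\label{eq:eig}
z_\star(\xi)=ic_\star|\xi|+a_\star\kappa-\nu_\star|\xi|^2+e_\star|\xi|^2,\qquad|e_\star|\le e .
\end{equation}
Here $c_\NS=c_\heat=0$, and $c_\pm$ are real and tend to $\pm\sqrt{5/3}$ as $\alpha\to1$. As $(\alpha,\xi)\to(1,0)$ we have $e_\star\to0$, $\cP_\heat\to\cP^0_\heat$, $J\to\jj$ and $\Pi\jj\to\jj$.
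\item If $\rho[\phi]=0$ and $u[\phi]=0$, then $\Lambda(0)\Pi(0)\phi=z_0\Pi(0)\phi$, where $z_0/\kappa\to-1$ as $\alpha\to1$.
\item We have $\|\Pi(\xi)Q_\alpha(\phi,\psi)\|_{E_+}\le C(\kappa+|\xi|)\,\mathsf b(\phi,\psi)$. Moreover, under~\eqref{eq:scaling}, for fixed $k$ and $Y=(\rho,u,\theta)\in\R^5$,
\[
\eps^{-1}\mm\Pi(\eps k)Q_\alpha(\jj Y,\jj Y)\longrightarrow\mathsf N_k(Y):=-i\big(0,\ (u\cdot k)u-\tfrac13|u|^2k,\ \tfrac53\theta\,u\cdot k\big).
\]
\end{enumerate}
\end{prop}

Our fixed point arguments ignore the sign of $F$. It is recovered from the next statement, in which $F_-=\max(-F,0)$.

\begin{prop}\label{p:pos}
There are $\eta,c,C>0$, depending on $G$ and uniform for $\alpha$ near $1$, with the following property. If $F=G+h$ solves~\eqref{eq:F} on $[\tau_1,\tau_2]$ and $\|h\|_\W\le\eta$ there, then
\[
\big\|\sup_xF_-(\tau_2)\big\|_E\le C\big\|\sup_xF_-(\tau_1)\big\|_E\,\exp\Big(-c(\tau_2-\tau_1)+C\int_{\tau_1}^{\tau_2}\|h\|_{\W_+}\d\tau\Big).
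\]
\end{prop}

Let us also record a uniqueness property. Let $G+h_1$ and $G+h_2$ be solutions that agree at the left end of an interval $I$ with $|I|\le1$. Let $D$ be the norm of $h_1-h_2$ in $L^\infty(I;\W)\cap L^1(I;\W_+)$. Proposition~\ref{p:general}(2) with $\gamma_0=C_0$ and~\eqref{eq:Q} give
\[
D\le CD\sum_{i=1,2}\big(\|h_i\|_{L^\infty(I;\W)}+\|h_i\|_{L^1(I;\W_+)}\big).
\]
We decrease $\eta$ if necessary and take $I$ short. It follows that a solution satisfying $\|h\|_\W\le\eta$ at all times is the only solution with its initial datum.

\section{Proof of the theorems}\label{sec:proofs}

We shall use the contraction principle in the following form.

\begin{lem}\label{l:picard}
On a Banach space, let $\mathcal L$ be linear with norm at most $1/2$, and let $\mathcal Q$ be bilinear with norm at most $C$. If $\|x_0\|\le1/(32C)$, the map $x\mapsto x_0+\mathcal Lx+\mathcal Q(x,x)$ is a contraction of ratio $3/4$ of the closed ball of radius $4\|x_0\|$.
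\end{lem}

\subsection{The hydrodynamic limit and stability}

Assume~\eqref{eq:scaling}. With $U^\eps(t):=e^{t\Lambda/\eps^2}$, equation~\eqref{eq:f} reads
\[
f^\eps=U^\eps(t)f^\eps_{\rm in}+\Psi^\eps[f^\eps,f^\eps],\qquad
\Psi^\eps[f_1,f_2](t):=\frac1\eps\int_0^tU^\eps(t-t')Q_\alpha(f_1,f_2)(t')\d t' .
\]
We measure slow and damped components differently. For a function $\phi$ on $[0,t)$, let
\[
|\phi|_{\flat,k}:=\big(\la k\ra^{-1}+\eps\big)\|\phi\|_{L^\infty E_+}+\la k\ra\|\phi\|_{L^1E_+},\qquad
|\phi|_\sharp:=\eps\|\phi\|_{L^\infty E}+\eps^{-1}\|\phi\|_{L^1E_+},
\]
and let $|\phi|_k$ be the infimum of $|\phi^\flat|_{\flat,k}+|\phi^\sharp|_\sharp$ over all decompositions $\phi=\phi^\flat+\phi^\sharp$. The Banach space $\X^\eps_t$ consists of the real functions $f\in C([0,t);\W)$ for which
\[
\|f\|_{\X^\eps_t}:=\sum_k|\widehat f(k)|_k<\infty .
\]
Interpolation between $L^1$ and $L^\infty$ in time gives
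\begin{equation}\label{eq:embed}
\|f\|_{L^2(0,t;\W)}+\eps\|f\|_{L^\infty(0,t;\W)}\le2\|f\|_{\X^\eps_t}.
\end{equation}

In the setting of Theorem~\ref{th:3}, let $g^\eps$ be the part of $g$ with frequencies $|k|\le\eps^{-1/2}$. By~\eqref{eq:V},
\begin{equation}\label{eq:geps}
\|g^\eps-g\|_{L^2(0,T;\W)}\to0,\qquad\eps\|g^\eps\|_{L^\infty(0,T;\W)}\lesssim\sqrt\eps .
\end{equation}
We look for $f^\eps=g^\eps+\delta^\eps$. The equation on $\delta^\eps$ is
\begin{equation}\label{eq:delta}
\delta^\eps=\mathcal D^\eps+\mathcal S^\eps+2\Psi^\eps[g^\eps,\delta^\eps]+\Psi^\eps[\delta^\eps,\delta^\eps],
\end{equation}
where
\[
\mathcal D^\eps:=U^\eps(t)\big(f^\eps_{\rm in}-g^\eps(0)\big),\qquad
\mathcal S^\eps:=U^\eps(t)g^\eps(0)+\Psi^\eps[g^\eps,g^\eps]-g^\eps .
\]
The next proposition is proved in Section~\ref{sec:delta}.

\begin{prop}\label{p:delta}
Under the assumptions of Theorem~\ref{th:3}, the following holds for $t\le T$ and small $\eps$, with constants independent of $t$ and $\eps$.
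\begin{enumerate}
\item For normalized $f_{\rm in}$, we have $\|U^\eps(\cdot)f_{\rm in}\|_{\X^\eps_t}\lesssim\|f_{\rm in}\|_\eps$.
\item We have $\displaystyle\|\Psi^\eps[f_1,f_2]\|_{\X^\eps_t}\lesssim\int_0^t\mathsf b(f_1,f_2)\lesssim\|f_1\|_{\X^\eps_t}\|f_2\|_{\X^\eps_t}$.
\item For every interval $I\subset[0,t)$, we have $\displaystyle\int_I\mathsf b(g^\eps,f)\lesssim\big(\|g\|_{L^2(I;\W)}+\sqrt\eps\big)\|f\|_{\X^\eps_t}$.
\item We have $\|\mathcal D^\eps\|_{\X^\eps_T}+\|\mathcal S^\eps\|_{\X^\eps_T}\to0$ as $\eps\to0$.
\end{enumerate}
If $\lambda<\lambda_c$, there is $c>0$ such that the bounds on $U^\eps$ and on the bilinear map $\Psi^\eps$ also hold for the norm $\|e^{ct}f\|_{\X^\eps_\infty}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:2}(1)]
Apply Lemma~\ref{l:picard} with $\mathcal L=0$ and the norm $\|e^{ct}f\|_{\X^\eps_\infty}$, and then use~\eqref{eq:embed}. For $\eta_0$ small we have $\eps\|f^\eps\|_\W\le\eta$, which gives uniqueness.
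\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}]
The operator $\mathcal L:=2\Psi^\eps[g^\eps,\cdot]$ is not small. However $g\in L^2(0,T;\W)$. By Proposition~\ref{p:delta}(2) and (3), there is therefore a subdivision $0=t_0<\dots<t_K=T$, independent of $\eps$, such that for small $\eps$
\[
\|\mathcal Lf\|_{\X^\eps_{t_i}}\le\frac14\sum_{j=1}^i\|f\|_{\X^\eps_{t_j}},\qquad1\le i\le K .
\]
The norm $\max_i2^{-i}\|f\|_{\X^\eps_{t_i}}$ is equivalent to that of $\X^\eps_T$, uniformly in $\eps$, and in this norm $\|\mathcal L\|\le1/2$. Lemma~\ref{l:picard} and Proposition~\ref{p:delta}(4) give a solution of~\eqref{eq:delta} with $\|\delta^\eps\|_{\X^\eps_T}\to0$.

The convergence follows from~\eqref{eq:embed} and~\eqref{eq:geps}. In particular $\eps\|f^\eps\|_\W\le\eta$ for small $\eps$. This gives uniqueness and, by Proposition~\ref{p:pos}, nonnegativity. If $T=\infty$, then $f^\eps\in L^2(0,\infty;\W)$. Hence $\|f^\eps(t)\|_\eps\le\eta_0$ at some time, from which Theorem~\ref{th:2}(1) applies.
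\end{proof}

\subsection{Instability}

We now perturb around a growing mode instead of a fluid solution, following the classical Lyapunov--Perron construction. The mode does not have to be the most unstable one. We write $\mathbf e_1=(1,0,0)$.

\begin{lem}\label{l:ancient}
Let $\mathsf n\in\{\rho,u\}$. Suppose that $\Lambda(\eps\mathbf e_1)$ has an eigenvalue $z$ with $a:=\re z>0$, and an associated generalized eigenvector $\phi$ with $\mathsf n[\phi]\ne0$. Then $G$ is $\mathsf n$-unstable.
\end{lem}

\begin{proof}
The function $h_0(\tau):=2\re\big(e^{ix_1}e^{\tau\Lambda(\eps\mathbf e_1)}\phi\big)$ solves the linearized equation for all $\tau\in\R$, and $\|h_0(\tau)\|_{\W_+}\lesssim e^{3a\tau/4}$ for $\tau\le0$.

By Proposition~\ref{p:general}(1), the operators $\Lambda(\eps k)$, $k\in\Z^3$, have altogether finitely many eigenvalues in the right half-plane. Choose $a<\gamma_0<\gamma<3a/2$ such that none of them has its real part in $[\gamma_0,\gamma]$. The resolvents are then bounded on $\re z=\gamma_0$, uniformly in $k$. Let $P$ be the finite rank spectral projector of $\Lambda$ associated with $\{\re z>\gamma\}$. For $\tau\le\tau_0\le0$ we define
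\[
\mathcal GS(\tau):=\int_{-\infty}^\tau e^{(\tau-\tau')\Lambda}(1-P)S(\tau')\d\tau'-\int_\tau^{\tau_0}e^{(\tau-\tau')\Lambda}PS(\tau')\d\tau' ,
\]
\[
\|h\|_\gamma:=\sup_{\tau\le\tau_0}e^{-\gamma\tau}\|h\|_\W+\int_{-\infty}^{\tau_0}e^{-\gamma\tau}\|h\|_{\W_+}\d\tau .
\]
The operator $\mathcal G$ preserves real functions, and $(\partial_\tau-\Lambda)\mathcal GS=S$. We estimate the first integral by Proposition~\ref{p:general}(2). For the second we use $\|e^{\tau\Lambda}P\|_{\W\to\W_+}\lesssim e^{\gamma_1\tau}$, valid for $\tau\le0$ and some $\gamma_1>\gamma$. This gives, uniformly in $\tau_0$,
\[
\|\mathcal GS\|_\gamma\lesssim\int_{-\infty}^{\tau_0}e^{-\gamma\tau}\|S\|_\W\d\tau .
\]
By~\eqref{eq:Q} it follows that
\begin{gather*}
\|\mathcal GQ_\alpha(h_0,h_0)\|_\gamma\lesssim e^{(\frac32a-\gamma)\tau_0},\qquad
\|\mathcal GQ_\alpha(h_0,h)\|_\gamma\lesssim e^{\frac34a\tau_0}\|h\|_\gamma,\\
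\|\mathcal GQ_\alpha(h,h')\|_\gamma\lesssim\|h\|_\gamma\|h'\|_\gamma .
\end{gather*}
For $\tau_0$ negative enough, Lemma~\ref{l:picard} gives a solution of $h_1=\mathcal GQ_\alpha(h_0+h_1,h_0+h_1)$ with $\|h_1\|_\gamma\le1$. With $h:=h_0+h_1$, the function $F:=G+h$ solves~\eqref{eq:F} on $(-\infty,\tau_0]$. We may assume that $\|h\|_\W\le\eta$ there.

The means of $\rho[h]$ and $u[h]$ are $O(e^{\gamma\tau})$. The first is constant, so it vanishes. The second is proportional to $e^{\kappa\tau}$, and it vanishes too. Indeed it is zero for $h_0$ and for $Q_\alpha(h,h)$, and by~\eqref{eq:moments} this property is preserved by $e^{\tau\Lambda}$ and $P$, hence by $\mathcal G$. Thus $F$ is normalized. Since $\|h\|_{\W_+}$ is integrable and $F_-\le|h|$, Proposition~\ref{p:pos} with $\tau_1\to-\infty$ shows that $F\ge0$.

The Fourier coefficient of $\mathsf n[h(\tau)]$ at $\mathbf e_1$ is $e^{z\tau}p(\tau)+O(e^{\gamma\tau})$, where $p$ is a polynomial with $p(0)=\mathsf n[\phi]\neq0$. As $\gamma>a$, it is nonzero at some time $\tau_*\le\tau_0$. Set $\delta_0:=\|\mathsf n[h(\tau_*)]\|_{L^1}$. Since $\|h(\tau)\|_\W\to0$ as $\tau\to-\infty$, the time translates of $F$ have the required properties.
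\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
By Proposition~\ref{p:general}(1), there is a circle in $\{\re z>0\}$, centered at $\kappa$, that avoids the spectrum of $\Lambda(\xi)$ for all small $\xi$. The associated spectral projector $P(\xi)$ has finite rank and is continuous in $\xi$. By~\eqref{eq:moments}, we have $u[R(z,0)\phi]=(z-\kappa)^{-1}u[\phi]$, and so $u[P(0)\phi]=u[\phi]$ for every $\phi$.

For small $\eps$, the functional $u_1$ is therefore not identically zero on the range of $P(\eps\mathbf e_1)$. Hence $u_1[\phi]\ne0$ for some generalized eigenvector $\phi$ of $\Lambda(\eps\mathbf e_1)$ whose eigenvalue has positive real part. By~\eqref{eq:moments} again,
\[
\rho[\Lambda(\eps\mathbf e_1)\phi]=-i\eps\,u_1[\phi]\ne0 .
\]
We conclude by applying Lemma~\ref{l:ancient} to the generalized eigenvector $\Lambda(\eps\mathbf e_1)\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}(2)]
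We use Proposition~\ref{p:slow} with $\bar\lambda=\lambda+1$. For $\star\in\{\NS,\heat\}$, we have $\eps^{-2}z_\star(\eps\mathbf e_1)\to a_\star\lambda-\nu_\star$. An eigenvector $J\cP_\star Y$ has moments $\cP_\star Y$. So $u\ne0$ for $\star=\NS$, and $\rho\ne0$ for $\star=\heat$ when $\eps$ is small. Lemma~\ref{l:ancient} applies as soon as $a_\star\lambda>\nu_\star$.
\end{proof}

\subsection{Inhomogeneous cooling states}

\begin{proof}[Proof of Theorem~\ref{th:4}]
We use a Lyapunov--Schmidt reduction. Apply Proposition~\ref{p:slow} with $\bar\lambda=4\nu_\heat$ and $e=\frac14\min_\star\nu_\star$. Define $\eps_\pm$ by $\nu_\heat\eps_-^2=\frac3{10}\kappa$ and $\nu_\heat\eps_+^2=\frac9{10}\kappa$. We fix $\alpha$ so close to $1$ that $\eps_+\le\xi_0$ and $z_0\neq0$, and we let $\eps$ vary in $[\eps_-,\eps_+]$.

We work with real normalized functions of $(x_1,v)$ that are even in $v_2$ and in $v_3$, and invariant under $(x_1,v_1)\mapsto(-x_1,-v_1)$. This class is preserved by $\Lambda$ and $Q_\alpha$. It contains no $\NS$ mode, by parity in $v_2$ and $v_3$. By~\eqref{eq:eig}, the acoustic eigenvalues have negative real part, and so does $z_\heat(n\eps\mathbf e_1)$ for $|n|\ge2$. Together with Proposition~\ref{p:slow}(1) and (3), this shows that the only eigenvalue that can vanish in our class is $\zeta(\eps):=z_\heat(\eps\mathbf e_1)$, on the modes $n=\pm1$.

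The antilinear map $\phi(v)\mapsto\overline{\phi(-v_1,v_2,v_3)}$ commutes with $\Lambda(\eps\mathbf e_1)$ and exchanges the two acoustic modes. Hence $\zeta(\eps)$ is real, and the eigenvector $\phi_\eps$ with $\rho[\phi_\eps]=1$ is invariant under this map. So $\Phi_\eps:=2\re(e^{ix_1}\phi_\eps)$ belongs to our class, and on this class the spectral projector is $\ell_\eps(\cdot)\Phi_\eps$ for a real linear form $\ell_\eps$. Since the eigenvalue is simple, $\zeta$, $\Phi_\eps$ and $\ell_\eps$ are continuous in $\eps$. By~\eqref{eq:eig}, $\zeta(\eps_-)>0>\zeta(\eps_+)$.

On each Fourier mode, the operator $\mathcal G_\eps:=-\Lambda^{-1}(1-\Phi_\eps\ell_\eps)$ is well defined from $E$ to $E_+$ and continuous in $\eps$. For large $|n|$ it is bounded by $C_0$. It is thus uniformly bounded and strongly continuous from $\W$ to $\W_+$. For small $s$, the equation
\[
h=\mathcal G_\eps Q_\alpha(s\Phi_\eps+h,s\Phi_\eps+h)
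\]
is a uniform contraction on a small ball of $\W_+$. Its solution is $O(s^2)$ and is continuous in $\eps$. The function $H:=G+s\Phi_\eps+h$ is stationary if
\[
\zeta(\eps)+s^{-1}\ell_\eps\big(Q_\alpha(s\Phi_\eps+h,s\Phi_\eps+h)\big)=0 .
\]
The second term is continuous in $\eps$ and is $O(s)$. So this equation has a root in $[\eps_-,\eps_+]$ when $s$ is small.

Finally, take $s$ so small that $\|H-G\|_{\W_+}<\min(\eta,c/C)$ in Proposition~\ref{p:pos}. Letting $\tau_2-\tau_1\to\infty$ there gives $H\ge0$.
\end{proof}

\section{Some results on the linearized operator}\label{sec:linear}

\subsection{A splitting with a finite rank part}

Splittings into a regular and a dissipative part in weighted $L^1$ spaces are used in~\cite{MM2,GMM,Tri,ALT1}. We need a version that is valid for all $\alpha$ and in which the regular part has finite rank. In Lemmas~\ref{l:kernel} and~\ref{l:split} we take $q\in\{3,4\}$, and $E,E_+$ stand for the spaces with weights $\la v\ra^q,\la v\ra^{q+1}$. Elsewhere $q=3$.

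Let $\nu:=\nu[G]$. This function is Lipschitz and comparable to $\la v\ra$, and $\nu\ge|v|$ by Jensen's inequality. We write $\Lambda(\xi)=\cT(\xi)+K$, where
\begin{gather*}
\cT(\xi)\phi:=-(\nu+iv\cdot\xi)\phi-\kappa\dv_v(v\phi),\qquad K\phi:=\int\phi(v)\,k_v\d v,\\
k_v:=k_v^+-|v-\cdot|\,G,\qquad k^+_v:=2Q^+_\alpha(\delta_v,G).
\end{gather*}

\begin{lem}\label{l:kernel}
The map $(\alpha,v,\phi)\mapsto Q^+_\alpha(\delta_v,\phi)$ is continuous from $(0,1]\times\R^3\times E_+$ to $E$. In particular, $Q_\alpha(\phi,\psi)\to Q_1(\phi,\psi)$ in $E$ as $\alpha\to1$, for all $\phi,\psi\in E_+$.
\end{lem}

\begin{proof}
Suppose that $\chi_j\to\chi$ in $C^1_{\rm loc}$ on an open set of full measure on which $\det D\chi\ne0$, and that $h_j\to h$ in $L^1$. Then the image of $h_j$ under $\chi_j$ converges in total variation to the image of $h$ under $\chi$, which is an integrable function. Indeed, by density and a partition of unity we may assume that $h_j=h$ is continuous and supported in a small ball where the maps are diffeomorphisms. The claim then follows from a change of variables.

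For fixed $\sigma$ we apply this to the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$, with $h=|w|\phi(v_*)\la\chi(v_*)\ra^q$. With $\beta=(1+\alpha)/4$, their Jacobians are
\[
\beta^3\Big(1-\sigma\cdot\frac w{|w|}\Big)\qquad\text{and}\qquad(1-\beta)^2\Big(1-\beta+\beta\,\sigma\cdot\frac w{|w|}\Big),
\]
which do not vanish outside the line $v+\R\sigma$. We then integrate in $\sigma$ by dominated convergence. The last assertion follows by integrating in $v$.
\end{proof}

\begin{lem}\label{l:split}
There are $b,C>0$ and a finite rank operator $\cA$, bounded on $L^1$ and with range in $C_c^\infty$, such that $\cB(\xi):=\Lambda(\xi)-\cA$ generates a $C_0$ semigroup on $E$ and
\begin{equation}\label{eq:B}
\sup_{\tau\ge0}e^{2b\tau}\|e^{\tau\cB(\xi)}\phi\|_E+\int_0^\infty e^{2b\tau}\|e^{\tau\cB(\xi)}\phi\|_{E_+}\d\tau\le C\|\phi\|_E .
\end{equation}
The same $b$, $C$ and $\cA$ can be used for all $\xi$, and for all $\alpha$ near $1$.
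\end{lem}

\begin{proof}
When $|v|=1$ and $v_*=0$, we have $|v'|^q+|v'_*|^q<|v'|^2+|v'_*|^2\le1$ for almost every $\sigma$. By compactness there is $\vartheta\in(0,\frac14)$ such that, in this configuration, $\int(|v'|^q+|v'_*|^q)\d\sigma\le1-4\vartheta$ for all $\alpha\in[0,1]$.

We equip $E$ with the equivalent norm $\|\phi\|=\int|\phi|m$, where $m=1+|v/R_0|^q$. Since $v\cdot\nabla m\le q|v|m/R_0$, we can choose $R_0$ such that $\kappa\,v\cdot\nabla m\le\vartheta\nu m$. The semigroup of $\cT(\xi)$ is explicit:
\begin{equation}\label{eq:T}
e^{\tau\cT(\xi)}\phi(v)=e^{-3\kappa\tau}\phi(e^{-\kappa\tau}v)\exp\Big(-\int_0^\tau\big(\nu(e^{-\kappa s}v)+ie^{-\kappa s}v\cdot\xi\big)\d s\Big).
\end{equation}
Along it, the derivative of the norm is $-\int(\nu m-\kappa v\cdot\nabla m)|e^{\tau\cT}\phi|$. Hence the solution of $\partial_\tau\phi=\cT\phi+S$ satisfies
\begin{equation}\label{eq:diss}
\|\phi(\tau)\|+(1-\vartheta)\int_0^\tau\|\nu\phi\|\le\|\phi(0)\|+\int_0^\tau\|S\| .
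\end{equation}

The velocities $v'$ and $v'_*$ differ by $O(|v_*|)$ from their values at $v_*=0$. Therefore
\[
\|k^+_v\|+\big\||v-\cdot|G\big\|\le(1-4\vartheta)R_0^{-q}|v|^{q+1}+C\la v\ra^q .
\]
As $\nu m\ge R_0^{-q}|v|^{q+1}$, there is $R_1$ such that
\begin{equation}\label{eq:large}
\|k^+_v\|+\big\||v-\cdot|G\big\|\le(1-3\vartheta)\nu(v)m(v)\qquad\text{for }|v|\ge R_1 .
\end{equation}
By Lemma~\ref{l:kernel}, there are a finite partition $(B_j)$ of the ball $\{|v|<R_1\}$ and functions $\phi_j\in C^\infty_c$ such that $\|k_v-\phi_j\|\le\frac18\inf\nu$ on $B_j$. We set $\cA\phi:=\sum_j\phi_j\int_{B_j}\phi$. Then
\begin{equation}\label{eq:rem}
\|(K-\cA)\phi\|\le(1-3\vartheta)\|\nu\phi\| .
\end{equation}
By~\eqref{eq:MM} and Lemma~\ref{l:kernel}, one choice of $R_0$, $R_1$ and $\cA$ gives~\eqref{eq:rem} for all $\alpha$ near $1$.

Estimates~\eqref{eq:diss} and~\eqref{eq:rem} are the hypotheses of the Miyadera--Voigt theorem~\cite[Section~III.3]{EN}. So $\cB=\cT+(K-\cA)$ generates a $C_0$ semigroup, given by a Dyson series that converges in $L^\infty E\cap L^1E_+$. Choose $b>0$ with $2b\le\vartheta\inf\nu$. The function $\phi(\tau)=e^{2b\tau}e^{\tau\cB}\phi$ solves $\partial_\tau\phi=\cT\phi+S$ with $\|S\|\le(1-2\vartheta)\|\nu\phi\|$. Now~\eqref{eq:diss} gives~\eqref{eq:B}.
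\end{proof}

By~\eqref{eq:B}, the operator $(z-\cB(\xi))^{-1}:E\to E_+$ is uniformly bounded for $\re z\ge-2b$. Multiplication by $v$ maps $E_+$ to $E$. By the resolvent identity, $(z-\cB(\xi))^{-1}$ is therefore analytic and uniformly Lipschitz in $(z,\xi)$ for $\re z>-2b$. We introduce the finite rank operator
\[
\cM(z,\xi):=(z-\cB(\xi))^{-1}\cA:E_+\to E_+ .
\]

\begin{lem}\label{l:high}
In $\{\re z\ge-b\}$, we have $\|\cM(z,\xi)\|\to0$ as $|z|+|\xi|\to\infty$, uniformly for $\alpha$ near $1$. As $\alpha\to1$, the operator $(z-\cB(\xi))^{-1}:E\to E_+$ converges strongly to its value at $\alpha=1$, and $\cM$ converges in norm, uniformly in $(z,\xi)$.
\end{lem}

\begin{proof}
We have $(z-\cB)^{-1}=\big(1+(z-\cB)^{-1}(K-\cA)\big)(z-\cT)^{-1}$. For the first assertion it is thus enough to show that $(z-\cT)^{-1}\phi\to0$ in $E_+$ when $\phi\in C_c^\infty$.

Since $\cT$ also satisfies~\eqref{eq:B}, the part $\tau\ge\tau_0$ of the integral $\int_0^\infty e^{-z\tau}e^{\tau\cT}\phi\d\tau$ is $O(e^{-b\tau_0})$ in $E_+$. Let $I$ be the remaining part. For $\tau\le\tau_0$, formula~\eqref{eq:T} reads $e^{\tau\cT}\phi=a(\tau,v)e^{-is(\tau)v\cdot\xi}$, where $a$ is Lipschitz and supported in a fixed ball, and $s'(\tau)=e^{-\kappa\tau}$. Expanding the square and integrating by parts in $v$, we get
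\[
\|I\|_{L^2_v}^2\le C(\tau_0)\int_0^{\tau_0}\!\!\int_0^{\tau_0}\frac{\mathrm d\tau\d\tau'}{1+|\xi||\tau-\tau'|}\xrightarrow[|\xi|\to\infty]{}0,
\]
uniformly in $z$. For bounded $\xi$, an integration by parts in $\tau$ gives $\|I\|_{L^2_v}=O(|z|^{-1})$. Since $I$ has bounded support, the first assertion follows.

Let now $\cB_1$ be the operator for $\alpha=1$. For $\psi\in C_c^\infty$, Lemma~\ref{l:kernel} and~\eqref{eq:MM} give $\cB\psi\to\cB_1\psi$ in $E$. Hence
\[
(z-\cB)^{-1}(z-\cB_1)\psi-\psi=(z-\cB)^{-1}(\cB-\cB_1)\psi\longrightarrow0\quad\text{in }E_+ .
\]
The functions $(z-\cB_1)\psi$ are dense in $E$, because $z-\cB_1:E_+\to E$ is an isomorphism. This proves strong convergence. As $\cA$ has finite rank, $\cM$ converges in norm. Uniformity follows from the Lipschitz bound and the first assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{p:general}}

The operator $\Lambda(\xi)=\cB(\xi)+\cA$ is a bounded perturbation of a generator. For $\re z>-2b$, the operator $z-\Lambda(\xi)$ is invertible if and only if $1-\cM(z,\xi)$ is, and then
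\begin{equation}\label{eq:R}
R(z,\xi)=(1-\cM(z,\xi))^{-1}(z-\cB(\xi))^{-1}.
\end{equation}
By the Weinstein--Aronszajn formula~\cite[Section~IV.6]{Kato}, the spectrum in this half-plane consists of the zeros of the holomorphic function $\det(1-\cM(z,\xi))$, and their orders are the algebraic multiplicities. With Lemma~\ref{l:high}, this proves (1).

For (2), consider $y(\tau):=\cA e^{\tau\Lambda(\xi)}\phi$. It takes values in a fixed finite-dimensional space, so Plancherel's theorem is available in time. Its Laplace transform is
\[
\cA R(z,\xi)\phi=\big(1+\cA R(z,\xi)\big)\,\cA(z-\cB(\xi))^{-1}\phi .
\]
By the assumption on $\phi$, the left-hand side is holomorphic near $\{\re z\ge\gamma_0\}$. By~\eqref{eq:B}, the function $\cA(z-\cB)^{-1}\phi$ belongs to the Hardy space $H^2$ of this half-plane, with norm at most $C\|\phi\|_E$. The factor $1+\cA R$ is bounded outside a compact set. So $\cA R\phi$ belongs to $H^2$ as well. Its norm can be computed on the boundary line, where $\|R\|\le C_1$. The Paley--Wiener theorem and the Cauchy--Schwarz inequality give
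\[
\int_0^\infty e^{-\gamma\tau}\|y\|_E\d\tau\lesssim\|e^{-\gamma_0\tau}y\|_{L^2(0,\infty;E)}\lesssim\|\phi\|_E .
\]
We conclude by applying~\eqref{eq:B} to the formula
\begin{equation}\label{eq:duh}
e^{\tau\Lambda(\xi)}\phi=e^{\tau\cB(\xi)}\phi+\int_0^\tau e^{(\tau-s)\cB(\xi)}\cA e^{s\Lambda(\xi)}\phi\d s .
\end{equation}
\qed

\subsection{Proof of Proposition~\ref{p:slow}}

\subsubsection{The elastic spectrum}
Let $\alpha=1$ and $\re z\ge0$. The operator $z-\Lambda(\xi):E_+\to E$ is Fredholm of index zero. Let $\psi$, with $|\psi|\lesssim\la v\ra^3$, annihilate its range. Testing it on the image of $\mu\bar\psi$ gives
\[
\int(z+iv\cdot\xi)|\psi|^2\mu\d v+\frac14\iiint|w|\mu\mu_*\,\big|\psi'+\psi'_*-\psi-\psi_*\big|^2\d\sigma\d v_*\d v=0 .
\]
Taking real parts, we see that $\psi$ is a collision invariant, hence a combination of $1$, $v$ and $|v|^2$. It then annihilates the range of $L$, so $(z+iv\cdot\xi)\psi=0$.

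Consequently $z-\Lambda(\xi)$ is invertible unless $z=0$ and $\xi=0$. In that case its range is $\Ker\mm$, so its kernel has dimension five and equals $\jj\C^5$. These two spaces are complementary. Thus $0$ is a semisimple eigenvalue of $L$ with projector $\mathbf P_0$.

\subsubsection{Separation of the slow modes}
Choose $r\in(0,b/2)$ such that $0$ is the only spectral value of $L$ in $\{\re z\ge-2r\}$. We use Lemma~\ref{l:high}, formula~\eqref{eq:R} and Rouch\'e's theorem for the determinant. For $\xi_0$ small, $|\xi|\le\xi_0$ and $\alpha$ near $1$, they show that $R(z,\xi)$ is uniformly bounded on $\{\re z\ge-2r,\ |z|\ge r\}$, and that
\[
\Pi(\xi):=\frac1{2\pi i}\oint_{|z|=r}R(z,\xi)\d z
\]
has rank five. The number $\xi_0$ will be decreased below, depending on $\bar\lambda$ and $e$.

Once $\xi_0$ is fixed, the previous step, Lemma~\ref{l:high} and compactness give $\sigma_0\in(0,r)$ such that $R(z,\xi)$ is uniformly bounded for $|\xi|\ge\xi_0$, $\re z\ge-2\sigma_0$ and $\alpha$ near $1$. Proposition~\ref{p:general}(2) then yields the first estimate of (1). For the second, we use~\eqref{eq:duh} with the splitting of Lemma~\ref{l:split} for $q=4$. Its finite rank part maps $E$ to $E_+$, so the first estimate implies the second after decreasing $\sigma_0$.

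On the circle $|z|=r$ we have the uniformly convergent expansion
\[
R(z,\xi)=\sum_{n\ge0}R(z,0)\big(-iv\cdot\xi\,R(z,0)\big)^n .
\]
By~\eqref{eq:R} and Lemma~\ref{l:high}, each term converges strongly from $E$ to $E_+$ as $\alpha\to1$. In particular $\Pi\jj\to\jj$ as $(\alpha,\xi)\to(1,0)$, and we may define $J:=\Pi\jj(\mm\Pi\jj)^{-1}$. Then $\mm J=\mathrm{Id}$, and $\Pi=J\mm\Pi$ because $\Pi$ has rank five. Moreover $\Lambda(\xi)J=JM$, where by~\eqref{eq:moments}
\begin{equation}\label{eq:M}
M(\xi)=\kappa\,\mathsf dJ(\xi)-i\mm\,(v\cdot\xi)J(\xi).
\end{equation}

\subsubsection{The slow eigenvalues}
We write $J(\xi)=J(0)+i|\xi|J^1(\omega)+O(|\xi|^2)$, uniformly in $\alpha$. As $\alpha\to1$, the coefficients tend to their elastic values. These are $\jj$ and $L^{-1}(1-\mathbf P_0)(v\cdot\omega)\jj$, as one sees by expanding $\Lambda J=JM$ and $\mm J=\mathrm{Id}$ to first order. For $\kappa\le\bar\lambda|\xi|^2$, formula~\eqref{eq:M} therefore becomes
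\begin{equation}\label{eq:Mexp}
M(\xi)=-i|\xi|A_\alpha+\kappa N-|\xi|^2D+|\xi|^2\big(O(|\xi|)+o(1)\big),
\end{equation}
where $o(1)\to0$ as $\alpha\to1$, and
\[
A_\alpha:=\mm(v\cdot\omega)J(0),\qquad N:=\mathsf d\jj\big|_{\alpha=1},\qquad D:=-\mm(v\cdot\omega)L^{-1}(1-\mathbf P_0)(v\cdot\omega)\jj .
\]

Let $Y=(\rho,u,\theta)$. For a Maxwellian of density $n$ and temperature $\Theta$, the quantity $\mathcal E$ is proportional to $n^2\Theta^{3/2}$. Hence $\mathcal E(\mu,\jj Y)=(\rho+\frac34\theta)\mathcal E(\mu,\mu)$. We also have $(1-\mathbf P_0)(v\cdot\omega)\jj Y=(\omega\cdot\mathbf\Phi u+\theta\,\omega\cdot\mathbf\Psi)\mu$, and
\begin{equation}\label{eq:flux}
\mm(v\cdot\omega\,\phi)=\Big(0,\int\mathbf\Phi\omega\,\phi\d v,\ \frac23\int\mathbf\Psi\cdot\omega\,\phi\d v\Big)\qquad\text{if }\mm\phi=0 .
\end{equation}
Using the isotropy of $L$, we find
\[
NY=(0,\ u,\ -2\rho-\theta),\qquad DY=\big(0,\ \nu_\NS(u+\tfrac13(u\cdot\omega)\omega),\ \tfrac53\nu_\heat\theta\big).
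\]

We have no rate for the convergence of $A_\alpha$, so we keep this matrix exactly and use its symmetries. It is real, linear in $\omega$, and equivariant under $O(3)$ because $G$ is radial. Therefore
\[
A_\alpha Y=\big(p_1\,u\cdot\omega,\ (p_2\rho+p_3\theta)\,\omega,\ p_4\,u\cdot\omega\big),
\]
with real coefficients $(p_1,p_2,p_3,p_4)\to(1,1,1,\frac23)$. Likewise $M(\xi)$ commutes with the orthogonal maps that fix $\xi$. It thus acts as a scalar $z_\NS$ on the velocities orthogonal to $\xi$, and it preserves the three-dimensional space with coordinates $(\rho,u\cdot\omega,\theta)$. Formula~\eqref{eq:eig} for $z_\NS$ is read off from~\eqref{eq:Mexp}.

On the three-dimensional space, $A_\alpha$ has the simple real eigenvalues $0$ and $\pm(p_1p_2+p_3p_4)^{1/2}$. With $c=\sqrt{5/3}$, its eigenvectors and their dual forms tend to
\[
(-1,0,1)\quad\text{with}\quad\tfrac15(3\theta-2\rho),\qquad\qquad(1,\pm c,\tfrac23)\quad\text{with}\quad\tfrac3{10}(\rho+\theta\pm c\,u\cdot\omega).
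\]
In this limiting basis, the diagonal entries of $N$ are $\frac35,-\frac3{10},-\frac3{10}$, and those of $D$ are $\nu_\heat,\nu_+,\nu_-$. By~\eqref{eq:Mexp}, the matrix $M/|\xi|$ is a perturbation of size $O(|\xi|)$ of $-iA_\alpha$. First order perturbation theory for simple eigenvalues gives~\eqref{eq:eig} with $e_\star=O(|\xi|)+o(1)$, and the same error on the projectors. This proves (2), for $\xi_0$ small and $\alpha$ near $1$.

For (3), identity~\eqref{eq:moments} gives $\rho[\Pi(0)\phi]=\rho[\phi]$ and, since $\kappa<r$, also $u[\Pi(0)\phi]=u[\phi]$. So $\Pi(0)\phi$ is a multiple of $J(0)(0,0,1)$. By~\eqref{eq:M}, we have $M(0)(0,0,1)=(0,0,z_0)$, and $z_0/\kappa\to-1$ by the formula for $N$.

\subsubsection{The projection of the collision term}
Applying $\mm$ to $(z-\Lambda(\xi))R(z,\xi)S=S$ and using~\eqref{eq:moments}, we get
\[
\mm\Pi(\xi)S=\mm S+\kappa\,\mathsf dZS-i\mm(v\cdot\xi\,ZS),\qquad Z:=\frac1{2\pi i}\oint_{|z|=r}R(z,\xi)\,\frac{\mathrm dz}z .
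\]
For $S=Q_\alpha(\phi,\psi)$, identity~\eqref{eq:energy} gives $|\mm S|\lesssim\kappa\|\phi\|_E\|\psi\|_E$. The bound in (4) follows.

As $(\alpha,\xi)\to(1,0)$, the operator $Z$ converges strongly to an operator that equals $-L^{-1}$ on $\Ker\mm$. Let $\phi=\jj Y$. The function $\mu e^{s\phi/\mu}$ is a Maxwellian for small $s$. Expanding its collision term to second order gives
\[
-L^{-1}Q_1(\phi,\phi)=(1-\mathbf P_0)\frac{\phi^2}{2\mu}.
\]
Gaussian integration yields $\int\mathbf\Phi\,\frac{\phi^2}{2\mu}=u\otimes u-\frac13|u|^2\mathrm{Id}$ and $\int\mathbf\Psi\,\frac{\phi^2}{2\mu}=\frac52\theta u$. Since $\kappa/\eps\to0$, the limit in (4) follows from Lemma~\ref{l:kernel} and~\eqref{eq:flux}.\qed

\section{The equation on $\delta^\eps$: proof of Proposition~\ref{p:delta}}\label{sec:delta}

We apply Proposition~\ref{p:slow} with $\bar\lambda=\lambda+1$, so that $\kappa\le\bar\lambda|\eps k|^2$ for all $k\ne0$ when $\eps$ is small. We take $e\le\frac12\min_\star\nu_\star$. If $\lambda<\lambda_c$, we also require $e\le\frac12\min_\star(\nu_\star-a_\star\lambda)$.

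\subsection{Continuity estimates for $U^\eps$}

By Proposition~\ref{p:slow}(2) and (3), there are $c,C>0$ such that
\begin{equation}\label{eq:flat}
\big\|e^{t\Lambda(\eps k)/\eps^2}\Pi(\eps k)\phi\big\|_{E_+}\le Ce^{-2c\la k\ra^2t}\|\Pi(\eps k)\phi\|_{E_+},\qquad 0\le t<T,
\end{equation}
provided that $\rho[\phi]$ and $u[\phi]$ vanish when $k=0$. For finite $T$ the constant contains a factor $e^{CT}$. If $\lambda<\lambda_c$, the choice of $e$ makes it independent of $T$.

We put the part $\Pi\phi$ in the norm $|\cdot|_{\flat,k}$, noting that $\eps\lesssim\la k\ra^{-1}$ when $\Pi(\eps k)\ne0$. We put the part $(1-\Pi)\phi$ in the norm $|\cdot|_\sharp$. By~\eqref{eq:flat} and Proposition~\ref{p:slow}(1),
\begin{equation}\label{eq:mode}
\big|e^{t\Lambda(\eps k)/\eps^2}\phi\big|_k\lesssim\la k\ra^{-1}\|\Pi(\eps k)\phi\|_{E_+}+\eps\|\phi\|_E .
\end{equation}
Summing over $k$ proves (1).

\subsection{The nonlinear and linear terms}

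We apply~\eqref{eq:mode} to $\eps^{-1}Q_\alpha(\phi,\psi)$, which has no mass and no momentum. Since $\kappa+\eps|k|\lesssim\eps\la k\ra$, Proposition~\ref{p:slow}(4) shows that the right-hand side is at most $C\mathsf b(\phi,\psi)$. The singular factor $\eps^{-1}$ is thus absorbed in both components. By Minkowski's inequality,
\begin{equation}\label{eq:Psimode}
\big|\widehat{\Psi^\eps[f_1,f_2]}(k)\big|_k\lesssim\int_0^t\sum_{k'}\mathsf b\big(\widehat f_1(k'),\widehat f_2(k-k')\big)\d t' .
\end{equation}
Summing over $k$ gives the first inequality of (2).

Next we decompose $f_2=f_2^\flat+f_2^\sharp$. The norms $|\cdot|_{\flat,k}$ control $f_2^\flat$ in $L^2\W_+$, and the norm $|\cdot|_\sharp$ controls $\eps^{-1}f_2^\sharp$ in $L^1\W_+$. For $I\subset[0,t)$ we obtain
\[
\int_I\|f_1\|_\W\|f_2\|_{\W_+}\le\big(\|f_1\|_{L^2(I;\W)}+\eps\|f_1\|_{L^\infty(I;\W)}\big)\|f_2\|_{\X^\eps_t}.
\]
With~\eqref{eq:embed}, this gives the second inequality of (2). Since the norms of $E$ and $E_+$ are equivalent on $\jj\C^5$, we have $\mathsf b(g^\eps,f)\lesssim\|g^\eps\|_\W\|f\|_{\W_+}$. So the same estimate and~\eqref{eq:geps} give (3).

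If $\lambda<\lambda_c$, the decay in~\eqref{eq:flat} and in Proposition~\ref{p:slow}(1) allows us to insert a factor $e^{ct}$ on the left of~\eqref{eq:mode}. The weighted estimates then follow in the same way.

\subsection{Contribution of the data and of the source term}

By~\eqref{eq:data} and~\eqref{eq:geps}, we have $\|f^\eps_{\rm in}-g^\eps(0)\|_\eps\to0$. Hence $\mathcal D^\eps\to0$ by (1).

By~\eqref{eq:mode} and~\eqref{eq:Psimode},
\[
|\widehat{\mathcal S^\eps}(k)|_k\lesssim\la k\ra^{-1}\sup_{t<T}|\widehat V(k)|+\la k\ra\int_0^T|\widehat V(k)|\d t+\int_0^T\big(|\widehat V|*|\widehat V|\big)(k)\d t .
\]
The right-hand side is independent of $\eps$ and summable in $k$. So it suffices to show that $|\widehat{\mathcal S^\eps}(k)|_k\to0$ for each fixed $k$. For fixed $k$, convergence to zero in $L^1\cap L^\infty(0,T;E_+)$ implies convergence to zero for $|\cdot|_k$.

By polarization, there are finitely many fixed vectors $Y_j\in\R^5$ such that the $k$-th Fourier coefficient of $V\otimes V$ is $\sum_j\chi_j(t)\,Y_j\otimes Y_j$, with $\chi_j\in L^1(0,T)$. Similarly,
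\[
\widehat{Q_\alpha(g^\eps,g^\eps)}(k)=\sum_j\chi^\eps_j(t)\,Q_\alpha(\jj Y_j,\jj Y_j),
\]
and $\chi_j^\eps\to\chi_j$ in $L^1(0,T)$ by~\eqref{eq:geps}. Set
\[
U_{\rm NSF}(t):=\sum_{\star\in\{\NS,\heat\}}e^{(a_\star\lambda-\nu_\star|k|^2)t}\,\cP^0_\star\quad\text{if }k\ne0,\qquad U_{\rm NSF}:=0\quad\text{if }k=0 .
\]
The Duhamel form of~\eqref{eq:NSF} is
\[
\widehat V(t,k)=U_{\rm NSF}(t)\widehat V(0,k)+\sum_j\int_0^t\chi_j(t')\,U_{\rm NSF}(t-t')\mathsf N_k(Y_j)\d t' .
\]
We compare it term by term with the kinetic formula.

\emph{The initial term.} It vanishes for $k=0$. For $k\neq0$, the vector $\widehat V(0,k)$ is fixed by $\cP^0_\NS+\cP^0_\heat$. By Proposition~\ref{p:slow}(2), the damped and acoustic components of $\jj\widehat V(0,k)$ therefore tend to zero in $E_+$. The two other exponents $\eps^{-2}z_\star(\eps k)$ tend to $a_\star\lambda-\nu_\star|k|^2$. Hence
\[
e^{t\Lambda(\eps k)/\eps^2}\jj\widehat V(0,k)-\jj U_{\rm NSF}(t)\widehat V(0,k)\longrightarrow0\quad\text{in }L^1\cap L^\infty(0,T;E_+).
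\]

\emph{The quadratic term.} By~\eqref{eq:mode}, we may replace $\chi^\eps_j$ by $\chi_j$. It remains to show that, for $\chi\in L^1(0,T)$ and $Y\in\R^5$, the function
\[
I^\eps(t):=\int_0^t\chi(t')\Big(\frac1\eps\,e^{(t-t')\Lambda(\eps k)/\eps^2}Q_\alpha(\jj Y,\jj Y)-\jj U_{\rm NSF}(t-t')\mathsf N_k(Y)\Big)\d t'
\]
satisfies $|I^\eps|_k\to0$. Since $|I^\eps|_k\lesssim\|\chi\|_{L^1}$ uniformly in $\eps$, we may assume that $\chi\in C^1_c(0,T)$. We estimate each component in $L^1\cap L^\infty(0,T;E_+)$.
\begin{itemize}[leftmargin=*]
\item The function $Q_\alpha(\jj Y,\jj Y)$ is bounded in $E_+$. By the second estimate of Proposition~\ref{p:slow}(1), the damped component is $O(\eps)$.
\item For $k=0$, the slow component is $O(\kappa/\eps)=O(\eps)$, by~\eqref{eq:flat} and Proposition~\ref{p:slow}(4).
\item For $k\ne0$, the $\NS$ and $\heat$ components converge to the term containing $U_{\rm NSF}$, by Proposition~\ref{p:slow}(2) and (4).
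\item For $k\neq0$, the acoustic components are bounded vectors multiplied by $\int_0^t\chi(t')e^{(t-t')\zeta}\d t'$, where $\zeta=\eps^{-2}z_\pm(\eps k)$. By~\eqref{eq:eig}, we have $\re\zeta\le-\frac12\nu_\pm$ and $|\zeta|\gtrsim\eps^{-1}$. An integration by parts shows that these components are $O(\eps)$.
\end{itemize}
Thus $\mathcal S^\eps\to0$ in $\X^\eps_T$, and Proposition~\ref{p:delta} is proved.\qed

\appendix
\section{Positivity}\label{app}

We prove Proposition~\ref{p:pos}. Estimating the negative part of a solution is a device used by Arkeryd and Nouri~\cite{AN} for stationary elastic problems. We keep the norm $\|\cdot\|$ and the constants of the proof of Lemma~\ref{l:split}, with $q=3$. Set
\[
\bar h(\tau,v):=\sum_k|\widehat h(\tau,k,v)|\ge\sup_x|h|,\qquad N(\tau,v):=\sup_xF_-\le\bar h .
\]
Equation~\eqref{eq:F} can be written as
\[
\partial_\tau F+\eps v\cdot\nabla_xF+\kappa\dv_v(vF)+\nu F=Q^+_\alpha(F,F)-\nu[h]F ,
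\]
and $F$ is absolutely continuous along almost every characteristic. We have $Q^+_\alpha(F,F)\ge-2Q^+_\alpha(F_+,F_-)$ and $F_+\le G+\bar h$. Moreover, $F$ can be negative only for $v$ in the set $\Omega_\tau:=\{\bar h>G\}$. By the chain rule along characteristics, $F_-$ is a subsolution of the same transport equation with the source
\[
\Sigma:=2\,\mathbf 1_{\Omega_\tau}Q^+_\alpha(G,N)+2Q^+_\alpha(\bar h,N)+\nu[\bar h]N ,
\]
which does not depend on $x$. Hence, for $\tau'<\tau$,
\begin{equation}\label{eq:N}
N(\tau)\le e^{(\tau-\tau')\cT(0)}N(\tau')+\int_{\tau'}^\tau e^{(\tau-s)\cT(0)}\Sigma(s)\d s .
\end{equation}

We claim that $\|\mathbf 1_{\Omega_\tau}k^+_v\|\le(1-3\vartheta)\nu(v)m(v)$ for all $v$, if $\eta$ is small. For $|v|\ge R_1$ this follows from~\eqref{eq:large}. The functions $k^+_v$ with $|v|\le R_1$ form a compact subset of $E$, by Lemma~\ref{l:kernel}. Since $G>0$ and $\int_{\Omega_\tau}G\le\int\bar h\le\eta$, their norms on $\Omega_\tau$ tend to zero uniformly as $\eta\to0$. For $\alpha$ near $1$ the same argument applies with $\mu$ as the reference density, because $\int_{\Omega_\tau}\mu\le\eta+\|G-\mu\|_{L^1}$. This proves the claim.

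The claim and~\eqref{eq:Q} give
\[
\|\Sigma\|\le(1-3\vartheta+C\eta)\|\nu N\|+C\|h\|_{\W_+}\|N\| .
\]
We choose $\eta$ such that $C\eta\le\vartheta$, and apply~\eqref{eq:diss} to the right-hand side of~\eqref{eq:N}. With $c=\vartheta\inf\nu$, we find that for all $\tau'<\tau$,
\[
\|N(\tau)\|\le\|N(\tau')\|+\int_{\tau'}^\tau\big(-c+C\|h(s)\|_{\W_+}\big)\|N(s)\|\d s .
\]
The continuous function $\|N\|$ therefore satisfies the corresponding differential inequality in the sense of distributions, and Gronwall's lemma ends the proof.\qed

\begin{thebibliography}{99}

\bibitem{Alo} R.~Alonso, \emph{Existence of global solutions to the Cauchy problem for the inelastic Boltzmann equation with near-vacuum data}, Indiana Univ. Math. J. 58 (2009).

\bibitem{ALT1} R.~Alonso, B.~Lods, I.~Tristani, \emph{Fluid dynamic limit of Boltzmann equation for granular hard-spheres in a nearly elastic regime}, arXiv:2008.05173.

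\bibitem{ALT2} R.~Alonso, B.~Lods, I.~Tristani, \emph{From Boltzmann equation for granular gases to a modified Navier--Stokes--Fourier system}, J. Stat. Phys. 187 (2022).

\bibitem{AN} L.~Arkeryd, A.~Nouri, \emph{On a Taylor--Couette type bifurcation for the stationary nonlinear Boltzmann equation}, J. Stat. Phys. 124 (2006).

\bibitem{BU} C.~Bardos, S.~Ukai, \emph{The classical incompressible Navier--Stokes limit of the Boltzmann equation}, Math. Models Methods Appl. Sci. 1 (1991).

\bibitem{BDKS} J.~J.~Brey, J.~W.~Dufty, C.~S.~Kim, A.~Santos, \emph{Hydrodynamics for granular flow at low density}, Phys. Rev. E 58 (1998).

\bibitem{CGT} K.~Carrapatoso, I.~Gallagher, I.~Tristani, \emph{The Navier--Stokes limit of kinetic equations for low regularity data}, arXiv preprint, March 2025.

\bibitem{DLSS} R.~Duan, S.~Liu, S.~Sakamoto, R.~M.~Strain, \emph{Global mild solutions of the Landau and non-cutoff Boltzmann equations}, Comm. Pure Appl. Math. 74 (2021).

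\bibitem{DB} J.~W.~Dufty, J.~J.~Brey, \emph{Hydrodynamic modes for granular gases}, Phys. Rev. E 68 (2003).

\bibitem{EP} R.~Ellis, M.~Pinsky, \emph{The first and second fluid approximations to the linearized Boltzmann equation}, J. Math. Pures Appl. 54 (1975).

\bibitem{EN} K.-J.~Engel, R.~Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{GT} I.~Gallagher, I.~Tristani, \emph{On the convergence of smooth solutions from Boltzmann to Navier--Stokes}, Ann. H. Lebesgue 3 (2020).

\bibitem{GZ} I.~Goldhirsch, G.~Zanetti, \emph{Clustering instability in dissipative gases}, Phys. Rev. Lett. 70 (1993).

\bibitem{GMM} M.~P.~Gualdani, S.~Mischler, C.~Mouhot, \emph{Factorization of non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{Haff} P.~K.~Haff, \emph{Grain flow as a fluid-mechanical phenomenon}, J. Fluid Mech. 134 (1983).

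\bibitem{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, second edition, Springer, 1976.

\bibitem{LL} Z.~Lei, F.-H.~Lin, \emph{Global mild solutions of Navier--Stokes equations}, Comm. Pure Appl. Math. 64 (2011).

\bibitem{McN} S.~McNamara, \emph{Hydrodynamic modes of a uniform granular medium}, Phys. Fluids A 5 (1993).

\bibitem{MFV} B.~Meerson, I.~Fouxon, A.~Vilenkin, \emph{Nonlinear theory of nonstationary low Mach number channel flows of freely cooling nearly elastic granular gases}, Phys. Rev. E 77 (2008).

\bibitem{MM1} S.~Mischler, C.~Mouhot, \emph{Cooling process for inelastic Boltzmann equations for hard spheres, Part II: self-similar solutions and tail behavior}, J. Stat. Phys. 124 (2006).

\bibitem{MM2} S.~Mischler, C.~Mouhot, \emph{Stability, convergence to self-similarity and elastic limit for the Boltzmann equation for inelastic hard spheres}, Comm. Math. Phys. 288 (2009).

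\bibitem{Rey} T.~Rey, \emph{A spectral study of the linearized Boltzmann equation for diffusively excited granular media}, arXiv preprint, 2013.

\bibitem{SMM} R.~Soto, M.~Mareschal, M.~Malek Mansour, \emph{Nonlinear analysis of the shearing instability in granular gases}, Phys. Rev. E 62 (2000).

\bibitem{Tri} I.~Tristani, \emph{Boltzmann equation for granular media with thermal force in a weakly inhomogeneous setting}, J. Funct. Anal. 270 (2016).

\bibitem{Vil} C.~Villani, \emph{Mathematics of granular materials}, J. Stat. Phys. 124 (2006).

\end{thebibliography}

\end{document}
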